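\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
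\newcommand{\ff}{\mathbf{f}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Crit}{Crit}

\begin{document}
\title[Bounded height for post-critically finite endomorphisms]{Bounded height for post-critically finite endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider post-critically finite endomorphisms of $\PP^k$ of degree $d\ge2$, in any dimension $k$. Our Main Theorem states that either such a map has height at most $H(k,d)$ in moduli space, or post-critical finiteness persists along a non-trivial algebraic family through it. For $k=1$ this is the theorem of Benedetto, Ingram, Jones and Levy. The proof carries the lifting property of Levin, Shen and van Strien over to the $p$-adic places. It shows that every non-zero multiplier of period $q$ divides $M^q$, for an explicit integer $M=M(k,d)$.
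\end{abstract}

\maketitle

\section{Introduction}
Post-critically finite (PCF) maps are the solutions of infinitely many systems of polynomial equations, whose degrees grow with the length of the critical orbits. It is natural to ask whether the solutions grow in complexity too. For example, is the height of the PCF endomorphisms of $\PP^k$ of a given degree bounded, and are there only finitely many of them over a given number field? An algebraic family of PCF maps is an obvious obstruction. Our Main Theorem says that it is the only one: in every dimension one has either {\em bounded height} or {\em persistence of post-critical finiteness along a family}.

The key tool is the {\em lifting property} of Levin, Shen and van Strien \cite{LSvS1,LSvS2}. They lift a holomorphic motion again and again by the dynamics. If all the lifts are defined and bounded on one disc, then the Cauchy estimate bounds their speeds, and hence the spectrum of the linearised lifting operator. We apply this principle to arcs through a periodic point, and we apply it at the finite places. Before stating our results formally, let us discuss earlier work and the approach taken here.

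For $k=1$, Thurston's rigidity theorem \cite{DH} implies that the only families of PCF maps are the flexible Latt\`es families. Silverman \cite{Si} conjectured that the remaining PCF maps have bounded height, and Benedetto, Ingram, Jones and Levy \cite{BIJL} proved this. They showed that a sufficiently attracting $p$-adic cycle attracts a critical point, deduced that the multipliers of PCF maps have bounded height, and concluded by McMullen's theorem on isospectral families \cite{Mc}. We follow the same plan, passing from multipliers to moduli. However, their $p$-adic argument is one-dimensional, and McMullen's classification is not available for $k\ge2$.

In higher dimension, Ingram \cite{In} obtained height bounds for a special class of regular polynomial endomorphisms. Gauthier, Taflin and Vigny \cite{GTV} proved that for $k\ge2$ the PCF maps are not Zariski dense, and that the critical height is comparable to a Weil height on some non-empty Zariski open subset of moduli space. This open set is not specified, and by their first result it can be chosen to contain no PCF map at all. To our knowledge, no height bound for general PCF maps was known in any dimension $k\ge2$.

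The archimedean size of the multipliers is now understood. After work of Ueda \cite{Ue}, Astorg \cite{As} and Le \cite{Le1}, Sun and Zhao \cite{SZ} showed that a cycle of a PCF map which is not superattracting has a repelling direction. Le \cite{Le2} then proved that every non-zero multiplier is algebraic and has all its conjugates outside the closed unit disc. We use Le's theorem. It gives no upper bound for the height of a multiplier $\kappa$, because this height is then carried entirely by the denominator of $1/\kappa$. We bound that denominator.

The link with \cite{LSvS1,LSvS2} is closer than an analogy. Koch \cite{Ko} showed that for polynomials the operation which lifts a configuration of marked points is an inverse branch of a PCF endomorphism of $\PP^k$. For a general PCF endomorphism, a periodic point may be critical and may lie at a bad singularity of the post-critical set. There is then no inverse branch, and most arcs have no lifts. As in \cite{LSvS2}, we first solve the lifting equations order by order. We do not use the averaging process of that paper: an approximation theorem and a homotopy take us from formal to actual lifts. The resulting lifts are algebraic, so they make sense over $\C_p$. There they converge on a common disc if $p>d^k$, and for the other primes the radius drops by at most a fixed factor at each step. Finally, in place of McMullen's theorem, we prove that post-critical finiteness persists along isospectral families.

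\subsection{Organisation of this paper}
The results are stated in \S\ref{sec:results}. In \S\ref{sec:outline} we reduce them to three steps, which are carried out in \S\ref{sec:A}--\ref{sec:C}. Applications to number fields are proved in \S\ref{sec:appl}. The appendices contain proofs of two known facts in the form in which we need them.

\section{Statement of results}\label{sec:results}

\subsection{Post-critically finite maps and their moduli}
Fix $k\ge1$ and $d\ge2$. Let $\End$ be the affine variety of endomorphisms of $\PP^k$ of algebraic degree $d$. Its quotient $\cM$ under conjugation by $\mathrm{PGL}_{k+1}$ is a geometric quotient, and is an affine variety over $\Q$, see \cite{PST,Lev}. We write $[f]$ for the class of $f$. We fix a closed embedding of $\cM$ in an affine space over $\Q$, and write $\hgt$ for the absolute logarithmic Weil height.

A map $f\in\End(\C)$ is {\em PCF} if its post-critical set
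$$D=\bigcup_{n\ge1}f^n(\Crit f)$$
is an algebraic hypersurface. A {\em multiplier of period $q$} is an eigenvalue of $Df^q(x)$, where $x$ is a point of period $q$.

\begin{definition}
A PCF map $f$ is {\em flexible} if $[f]$ lies on an irreducible subvariety of $\cM_\C$ of positive dimension, all of whose points are classes of PCF maps.
\end{definition}

\begin{example}
For $k=1$ the flexible maps are the flexible Latt\`es maps, by \cite{DH}. Their symmetric products are flexible in higher dimension, see \cite{GHK}.
\end{example}

\subsection{The statement of the Main Theorem}
\begin{mainthm}
There is a constant $H=H(k,d)$ such that for every PCF map $f\in\End(\C)$ one has
\begin{enumerate}
\item {\em either bounded height:} $[f]\in\cM(\Qbar)$ and $\hgt([f])\le H$;
\item {\em or persistence:} $f$ is flexible.
\end{enumerate}
\end{mainthm}

No assumption is made on the singularities of $D$. The second alternative cannot be removed, by Corollary~\ref{cor:finite}(3) below. Our proof does not give an explicit value for $H$, and we do not classify the flexible maps.

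\subsection{The multipliers}
The bound for the multipliers is explicit. Put
$$N=d^k,\qquad M=(N!)^{2\cdot N!}.$$

\begin{theorem}\label{thm:mult}
Let $f\in\End(\C)$ be PCF and let $\kappa\neq0$ be a multiplier of period $q$. Then $M^q/\kappa$ is an algebraic integer, and $\hgt(\kappa)\le q\log M$. In particular, $|\kappa|_v\ge1$ at every place $v$ above a prime $p>d^k$.
\end{theorem}

\begin{example}
Small primes do contribute. The map $[z_0^d:\dots:z_k^d]$ has the multiplier $d$ at $[1:\dots:1]$, so this point is $p$-adically attracting when $p$ divides $d$.
\end{example}

The archimedean part of Theorem~\ref{thm:mult} is the following result, which we quote.

\begin{theorem}[{Le \cite[Main Theorem and Corollary 8.1]{Le2}}]\label{thm:Le}
Every multiplier $\kappa$ of a PCF endomorphism of $\PP^k$ is algebraic. If $\kappa\ne0$, then every Galois conjugate of $\kappa$ has modulus greater than one.
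\end{theorem}

\subsection{Applications to maps over number fields}
The {\em degree} of a point of $\cM(\Qbar)$ is the degree of its residue field over $\Q$.

\begin{coro}\label{cor:finite}
Let $\delta\ge1$.
\begin{enumerate}
\item Only finitely many non-flexible PCF classes have degree at most $\delta$.
\item The PCF classes of degree at most $\delta$ are contained in a finite union of closed subvarieties of $\cM$ which consist of PCF classes.
\item Every flexible class lies on an irreducible subvariety defined over $\Qbar$ which consists of PCF classes and has points of arbitrarily large height.
\end{enumerate}
\end{coro}

\begin{coro}\label{cor:units}
Let $f$ be a PCF map defined over a number field. Then its non-zero multipliers, of all periods, are units at every place of good reduction above a prime $p>d^k$.
\end{coro}

\section{Outline of the proof of the Main Theorem}\label{sec:outline}
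Let us recall the scheme of \cite{LSvS1,LSvS2}. One realises an eigenvector as the speed of a motion, lifts this motion infinitely often, and compares the speeds of the lifts with the Cauchy estimate. The following is an algebraic version of the lifting property.

\begin{definition}
Let $x$ be a point of period $q$ and let $v\in T_x\PP^k$. A {\em sequence of lifts at $(x,v)$} is a sequence of germs of holomorphic maps $h_n\colon(\C,0)\to\PP^k$, $n\ge0$, such that
$$f\circ h_{n+1}=h_n,\qquad h_{jq}(0)=x\ \text{ for all }j\ge0,\qquad h_0'(0)=v.$$
Let $L_n\subset\C((t))$ be the field generated over $\C(t)$ by the affine coordinates of $h_n$. The sequence is {\em admissible} if each $L_n$ is finite over $\C(t)$, and there is one finite set $\Sigma\subset\C$ such that every $L_n$ is unramified over $\C\setminus\Sigma$.
\end{definition}

For $f\in\End$ and $n\ge1$ put
$$\Lambda_n(f)=\prod_{f^n(x)=x}\big(T-\det Df^n(x)\big),$$
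where fixed points are counted with multiplicity. The fixed point scheme is finite and flat over $\End$. So the coefficients of this polynomial in $T$ are regular functions on $\cM$, defined over $\Q$. We call a family {\em isospectral} if every $\Lambda_n$ is constant on it.

The proof is divided into three steps.

\begin{ThmA}
Let $f$ be PCF, let $x$ have period $q$, and let $v$ be an eigenvector of $Df^q(x)$ with eigenvalue $\kappa\ne0$. Then there is an admissible sequence of lifts at $(x,v)$.
\end{ThmA}

\begin{ThmB}
Let $f\in\End(\C)$, let $x,q,v,\kappa$ be as in Theorem A, and assume that there is an admissible sequence of lifts at $(x,v)$. Then $|\iota(\kappa)|_p\ge|M|_p^{\,q}$ for every prime $p$ and every field isomorphism $\iota\colon\C\to\C_p$.
\end{ThmB}

\begin{ThmC}
Let $(f_w)_{w\in W}$ be an isospectral algebraic family in $\End$, parametrised by a smooth irreducible affine curve over $\C$. If one member of the family is PCF, then all of them are.
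\end{ThmC}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
By Theorem~\ref{thm:Le}, $\kappa$ is algebraic. Every embedding $\Q(\kappa)\to\C_p$ extends to an isomorphism $\C\to\C_p$. So Theorems A and B show that $M^q/\kappa$ is integral at every finite place. By Theorem~\ref{thm:Le}, the archimedean places do not contribute to $\hgt(1/\kappa)$. Hence
$$\hgt(\kappa)=\hgt(1/\kappa)\le q\sum_p\log|M|_p^{-1}=q\log M.\qedhere$$
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The equations $\Lambda_n(f)=\Lambda_n(g)$, $n\ge1$, define a closed subset of $\cM\times\cM$, and finitely many of them suffice. So there is $n_0$ such that the morphism $\Lambda=(\Lambda_1,\dots,\Lambda_{n_0})$ from $\cM$ to affine space has isospectral fibres. If $f$ is PCF, then by Theorem~\ref{thm:mult} each root of $\Lambda_n(f)$ has height at most $kn\log M$. Therefore
\begin{equation}\label{eq:Lam}
\Lambda(f)\text{ is algebraic, and }\hgt(\Lambda(f))\le H_0(k,d).
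\end{equation}

Let $Z$ be an irreducible component of a fibre of $\Lambda$. Its preimage in $\End$ is irreducible, because the quotient is geometric and the group is connected. Any two points of this preimage lie on an irreducible curve in it. Applying Theorem C to the normalisation of that curve, we obtain:
\begin{equation}\label{eq:comp}
\text{if $Z$ contains one PCF class, then it consists of PCF classes.}
\end{equation}

Now let $f$ be PCF and not flexible. By (\ref{eq:comp}), $[f]$ belongs to the set $\cM^\circ$ of points which are isolated in their fibre. By (\ref{eq:Lam}), $[f]$ is then algebraic. The set $\cM^\circ$ is Zariski open and $\Lambda$ is quasi-finite on it, so
\begin{equation}\label{eq:qf}
\hgt(y)\le C\big(\hgt(\Lambda(y))+1\big)\quad\text{for }y\in\cM^\circ(\Qbar).
\end{equation}
Indeed, on an irreducible subvariety $V\subset\cM^\circ$ each coordinate of $y$ satisfies a polynomial equation whose coefficients are polynomials in $\Lambda(y)$, with leading coefficient not identically zero on $V$. This gives the inequality outside a proper closed subset of $V$, and (\ref{eq:qf}) follows by Noetherian induction. Together, (\ref{eq:Lam}) and (\ref{eq:qf}) give the first alternative.
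\end{proof}

\subsection{Where lifts exist}
We end this section with a lemma which allows us to lift maps into $D$. The connectedness argument in its proof goes back to Ueda \cite{Ue}.

Let $f$ be PCF. Fix a Whitney stratification of $\PP^k$ into finitely many smooth, connected, Zariski locally closed strata, one of which is $\PP^k\setminus D$.

\begin{lemma}\label{lem:cover}
For every stratum $S$ and every $n\ge1$, the map $f^n\colon f^{-n}(S)\to S$ is a finite covering with holomorphic local sections. The local degree of $f^n\colon\PP^k\to\PP^k$ is locally constant on $f^{-n}(S)$.
\end{lemma}

\begin{proof}
By the Thom--Mather theorem \cite[Part I, \S1.4]{GM}, each point of $S$ has a neighbourhood $V$ which is homeomorphic, respecting the strata, to the product of a ball in $S$ with an open cone. Hence each $y\in S\cap V$ has arbitrarily small neighbourhoods $V'$ for which the inclusion $V'\setminus D\subset V\setminus D$ is a homotopy equivalence.

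Let $U$ be a component of $f^{-n}(V)$. The set $U\setminus f^{-n}(D)$ is connected. It is a covering of $V\setminus D$, since $D$ contains the critical values of $f^n$. So the part of it lying over $V'\setminus D$ is connected too. This part is dense in $U\cap f^{-n}(V')$, which is therefore connected. As $V'$ is arbitrarily small, $y$ has exactly one preimage in $U$. The local degree at this preimage is the degree of $f^n\colon U\to V$, and so does not depend on $y$.

Thus $f^n\colon U\cap f^{-n}(S)\to S\cap V$ is a proper continuous bijection. Its inverse is a continuous map on a complex manifold with analytic graph, and so is holomorphic.
\end{proof}

\section{Admissible sequences of lifts}\label{sec:A}
In this section we prove Theorem A. It is close in spirit to the construction of an algebraic core in \cite{SZ}, but we give an independent proof. Put $g=f^q$, take an affine chart in which $x=0$, and let $A=Dg(0)$.

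\subsection{Formal lifts}
\begin{lemma}\label{lem:formal}
There are formal arcs $\gamma_j\in(t\C[[t]])^k$, $j\ge0$, with $g\circ\gamma_{j+1}=\gamma_j$ and $\gamma_0'(0)=v$.
\end{lemma}

\begin{proof}
The arcs $\gamma_j=\kappa^{-j}vt$ solve the equations modulo $t^2$. Suppose that
$$g\circ\gamma_{j+1}-\gamma_j=e_jt^m+O(t^{m+1})\quad\text{for all }j,$$
where $m\ge2$. Adding $u_jt^m$ to $\gamma_j$ gains one order provided that $u_j=Au_{j+1}+e_j$ for all $j$. Split $\C^k$ into a subspace on which $A$ is invertible and one on which it is nilpotent. On the first, take $u_0=0$ and $u_{j+1}=A^{-1}(u_j-e_j)$. On the second, take $u_j=\sum_{i\ge0}A^ie_{j+i}$, which is a finite sum. The lemma follows by induction on $m$.
\end{proof}

\subsection{From formal to algebraic lifts}
\begin{lemma}\label{lem:alg}
There is a holomorphic germ $h$, algebraic over $\C(t)$, with $h(0)=0$ and $h'(0)=v$, which has the following property. For every $j\ge1$ there is a holomorphic germ $\eta$ with $\eta(0)=0$ and $g^j\circ\eta=h$.
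\end{lemma}

\begin{proof}
Let $X$ be the Zariski closure of $\gamma_0$. This is the irreducible variety defined by the polynomials which vanish on $\gamma_0$. Let $S$ be the stratum for which $S\cap X$ is Zariski open and dense in $X$. Choose a polynomial $Q$ on our chart which vanishes on $X\setminus S$ but not on $X$. Then
$$Q\circ\gamma_0=ct^e+O(t^{e+1})\quad\text{with }c\ne0.$$

By the valuative criterion of properness, $\gamma_0$ lifts to a resolution of singularities of $X$. Take \'etale coordinates at the centre of the lifted arc. In these coordinates the resolution is an algebraic holomorphic germ $\psi\colon(\C^s,0)\to(X,0)$, and $\gamma_0=\psi\circ\alpha$ for a formal arc $\alpha$. Let $\beta$ be the Taylor polynomial of $\alpha$ of degree $e+1$, and put $h=\psi\circ\beta$. This germ is algebraic, and $h'(0)=v$.

Fix $j$. The analytic system $g^j(y)=\psi(a)$ has the formal solution $(\gamma_j,\alpha)$. By Artin's approximation theorem \cite{Ar}, it has a convergent solution $(\eta_0,\alpha_0)$ which agrees with $(\gamma_j,\alpha)$ modulo $t^{e+2}$. Consider the homotopy
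$$H_\theta(t)=\psi\big((1-\theta)\alpha_0(t)+\theta\beta(t)\big),\qquad0\le\theta\le1.$$
We have $Q(H_\theta(t))=ct^e+O(t^{e+1})$ uniformly in $\theta$. So for small $\eps>0$ the homotopy maps $[0,1]\times\{0<|t|<\eps\}$ into $S$. Since $\eta_0$ lifts $H_0$, Lemma~\ref{lem:cover} gives a lift $\eta_\theta$ of $H_\theta$ by $g^j$, holomorphic in $t$ on the punctured disc.

Take a neighbourhood $V$ of $0$ so small that the component $U$ of $g^{-j}(V)$ containing $0$ is bounded in the chart, and its closure contains no other preimage of $0$. Reducing $\eps$, we may assume that the homotopy takes values in $V$. By connectedness its lift takes values in $U$. Hence $\eta=\eta_1$ extends holomorphically to $t=0$, with $\eta(0)=0$ and $g^j\circ\eta=H_1=h$.
\end{proof}

\begin{proof}[Proof of Theorem A]
As $g^j$ is finite, there are only finitely many germs $\eta$ for each $j$. By K\"onig's lemma we can choose them compatibly, so that $h_0=h$ and $g\circ h_{(j+1)q}=h_{jq}$. Applying $f$, we fill in the remaining indices and obtain a sequence of lifts at $(x,v)$.

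The fibres of $f$ have length $N$, so
\begin{equation}\label{eq:deg}
L_n\subset L_{n+1}\quad\text{and}\quad[L_{n+1}:L_n]\le N.
\end{equation}
In particular, each $L_n$ is finite over $\C(t)$. Let $\Gamma_n$ be the smooth projective curve with function field $L_n$, and regard $h_n$ as a morphism $\Gamma_n\to\PP^k$. There is a stratum $S$ containing $h_0(y)$ for all $y$ outside a finite set $\Sigma_0\subset\Gamma_0$.

Let $y'\in\Gamma_n$ lie above a point $y\notin\Sigma_0$. By Lemma~\ref{lem:cover}, near $y'$ the map $h_n$ is the composition of $\Gamma_n\to\Gamma_0$, of $h_0$, and of a holomorphic local section of $f^n$ over $S$. So the coordinates of $h_n$ are meromorphic functions of a local parameter at $y$. They generate $L_n$ over $L_0$, and hence $\Gamma_n\to\Gamma_0$ is unramified at $y'$. We may therefore take for $\Sigma$ the finite branch values of $t\colon\Gamma_0\to\PP^1$ together with the finite values of $t$ on $\Sigma_0$.
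\end{proof}

\section{The lifting property at a finite place}\label{sec:B}
In this section we prove Theorem B. Admissibility is a purely algebraic condition on formal power series. So we may apply $\iota$ to all coefficients and work over $K=\C_p$. We omit $\iota$ and the index $p$ from the notation, and use the maximum norm on vectors.

For $r\in|K^*|$, let $A_r$ be the ring of power series in $t$ which converge on $\{|t|\le r\}$. It is a principal ideal domain, and its units have constant modulus on this disc. The next lemma is a form of a theorem of Dwork and Robba \cite{DR}, see also \cite{Lu}. It is proved in Appendix~\ref{app:DR}.

\begin{lemma}\label{lem:DR}
Let $E$ be a finite \'etale algebra of rank at most $m$ over $A_r[1/t]$, and let $\phi\colon E\to K((t))$ be a homomorphism of $A_r[1/t]$-algebras. Then $\phi(E)\subset A_{r'}[1/t]$ whenever $r'<|m!|^{2\cdot m!}\,r$.
\end{lemma}

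\subsection{The radii of the lifts}
Fix $b\in|K^*|$ with $b<|M|$.

\begin{lemma}\label{lem:radii}
There is $r_0\in|K^*|$ such that $L_n\subset\Frac A_{r_n}$ for all $n\ge0$, where $r_n=r_0b^n$.
\end{lemma}

\begin{proof}
We may assume that $0\in\Sigma$. Let $O$ be the ring of regular functions on $\mathbb A^1\setminus\Sigma$, and let $O_n$ be its integral closure in $L_n$. Each $O_n$ is finite \'etale over $O$. So $O_{n+1}$ is finite \'etale over $O_n$, and its rank is at most $N$ by (\ref{eq:deg}), which holds for any sequence of lifts.

For small $r$ we have $O\subset A_r[1/t]$. Lemma~\ref{lem:DR}, applied to $O_0\otimes_OA_r[1/t]$, gives $r_0$ with $O_0\subset A_{r_0}[1/t]$. If $O_n\subset A_{r_n}[1/t]$, we apply the same lemma with $m=N$ to the multiplication map
$$O_{n+1}\otimes_{O_n}A_{r_n}[1/t]\longrightarrow K((t)),$$
and get $O_{n+1}\subset A_{r_{n+1}}[1/t]$. Since $L_n=\Frac O_n$, the lemma follows.
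\end{proof}

\subsection{The lifts are uniformly bounded}
The next argument is the non-archimedean form of Ueda's proof that lifts form a normal family \cite{Ue}.

\begin{proof}[Proof of Theorem B]
Let $F$ be a homogeneous lift of $f$. There is $c\ge1$ such that $c^{-1}\|z\|^d\le\|F(z)\|\le c\|z\|^d$ on $K^{k+1}$. Iterating, we get
\begin{equation}\label{eq:green}
c^{-1}\|F^n(z)\|^{1/d^n}\le\|z\|\le c\,\|F^n(z)\|^{1/d^n}.
\end{equation}

By Lemma~\ref{lem:radii}, $h_n$ is represented by a vector $\hat h_n\in A_{r_n}^{k+1}$ whose entries generate the unit ideal. The vectors $F^n(\hat h_n)$ and $\hat h_0$ represent the same map, and neither vanishes on $\{|t|\le r_n\}$. So they differ by a unit of $A_{r_n}$. Multiplying $\hat h_n$ by a constant, we may assume that this unit has modulus one. The function $\|\hat h_0\|$ is bounded away from $0$ and $\infty$ on $\{|t|\le r_0\}$. By (\ref{eq:green}) there is therefore a constant $C$ with
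$$C^{-1}\le\|\hat h_n(t)\|\le C\quad\text{for all $n$ and all }|t|\le r_n.$$

Choose coordinates in which $x=[1:0:\dots:0]$. In the corresponding affine chart, the Cauchy estimate gives
$$\|h_{jq}'(0)\|\le C^2r_0^{-1}b^{-jq}.$$
On the other hand, $Df^{jq}(x)\,h_{jq}'(0)=v$. So the component of $h_{jq}'(0)$ in the generalised eigenspace of $\kappa$ is $\kappa^{-j}v$. Letting $j\to\infty$ we obtain $|\kappa|\ge b^q$. Finally, let $b$ tend to $|M|$.
\end{proof}

\section{Persistence of post-critical finiteness}\label{sec:C}
In this section we prove Theorem C. Let $f_0$ be the PCF member of the family and let $D$ be its post-critical set. We also write $w$ for a local parameter at the point $0\in W$. By Theorem~\ref{thm:Le}, each periodic point $x$ of $f_0$ has a holomorphic continuation $x(w)$ for $w$ near $0$. Isospectrality implies that for each $n$,
\begin{equation}\label{eq:iso}
\det Df_w^n(z)\text{ takes finitely many values on }\{(w,z):f_w^n(z)=z\}.
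\end{equation}

Passing to an iterate changes neither the hypothesis nor the conclusion. So we assume that every periodic component of $D$ is fixed. Put $\ff(w,z)=(w,f_w(z))$ on $W\times\PP^k$, and call an irreducible subvariety {\em horizontal} if it projects onto $W$. The components of $\Crit\ff$ are horizontal hypersurfaces. It suffices to show that each of them is preperiodic under $\ff$.

Fix such a component $\cC$. Its fibre over $0$ contains a component $Y$ of $\Crit f_0$. Choose $m\ge1$ so that $X=f_0^m(Y)$ is a fixed component of $D$. We distinguish two cases, according to whether $X$ is critical. In both we use the following fact, which is proved in Appendix~\ref{app:cycles}.

\begin{lemma}\label{lem:cycles}
Let $f\in\End(\C)$ and let $X$ be an irreducible subvariety with $f(X)=X$. Then every non-empty Zariski open subset of $X$ contains a whole cycle of $f$.
\end{lemma}

\subsection{The repelling case}
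Assume that $X\not\subset\Crit f_0$. We will show that the hypersurface $\cZ=\ff^m(\cC)$ is fixed.

Let $S$ be the stratum which is dense in $X$. Let $X_1$ be the set of points of $S$ lying on no other component of $D$, and consider the open set $\Omega=(\PP^k\setminus D)\cup X_1$. Then
\begin{equation}\label{eq:noncrit}
\text{a cycle of $f_0$ which meets $\Omega$ contains no critical point.}
\end{equation}
This is clear for a cycle which meets $\PP^k\setminus D$. A point of $X_1$ of period $n$ lies in the connected set $X\cap f_0^{-n}(S)$. By Lemma~\ref{lem:cover} the local degree of $f_0^n$ is constant on this set, and it equals one because $X$ is fixed and not critical. This proves (\ref{eq:noncrit}).

The hypersurface $Y$ is not periodic, while all components of $D$ are preperiodic. So for large $l_0$, a component $Y_1$ of $f_0^{-l_0}(Y)$ is not contained in $D$. Put
$$X'=X_1\setminus f_0^{l_0+m}(Y_1\cap D).$$
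This is a non-empty Zariski open subset of $X$, and each of its points is the image under $f_0^{l_0+m}$ of a point of $Y_1\setminus D$.

\begin{lemma}\label{lem:mis}
If $x\in X'$ is periodic, then $(w,x(w))\in\cZ$ for all $w$ near $0$.
\end{lemma}

The first step of the proof follows \cite[\S3.1]{Ji}. The second is a version of the argument that Misiurewicz parameters bifurcate, see \cite{BBD}.

\begin{proof}
Let $q$ be the period of $x$. By (\ref{eq:noncrit}) and Theorem~\ref{thm:Le}, $x$ is repelling. So there are a small ball $U\subset\Omega$ about $x$ and, for $w$ near $0$, inverse branches $g_w\colon U\to U$ of $f_w^q$, such that $g_w^n\to x(w)$ uniformly.

{\bf Step 1.} We show that there are $a\in U$ and $l\ge0$ with $f_0^l(a)\in Y$ and $f_0^{l+m}(a)=x$.

Take $y\in Y_1\setminus D$ with $f_0^{l_0+m}(y)=x$. The line through $x$ and $y$ meets $D$ in a finite set. So it contains an embedded holomorphic disc $h\colon\D\to\PP^k$ which passes through $y$, has $h(0)=x$, and meets $D$ only at $t=0$. Since $f_0^{nq}$ is a covering over $\PP^k\setminus D$, the germ $g_0^n\circ h$ extends to a lift $h_n\colon\D\to\PP^k$ of $h$ by $f_0^{nq}$. The lifts of a given holomorphic map by the iterates of an endomorphism form a normal family \cite[Theorem 2.1]{Ue}. Since $h_n\to x$ near $0$, the same holds on all of $\D$. Thus $y$ has an iterated preimage $a\in U$, as required.

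{\bf Step 2.} Suppose that the lemma fails. Then $(w,x(w))\notin\cZ$ for small $w\ne0$. Put $j=l+m$, and define maps into $\C^k$ near $(0,a)$ by
$$\Phi(w,z)=f_w^j(z)-x(w),\qquad\Phi_n(w,z)=f_w^j(z)-g_w^n(z).$$
Choose a small ball $U'\subset U$ about $a$, and then a small disc $\Delta$ about $0$, so that $\Phi\ne0$ on $\overline\Delta\times\partial U'$. Let $\rho$ be a local equation of the hypersurface $\ff^{-l}(\cC)$ at $(0,a)$.

If $\Phi(w,z)=\rho(w,z)=0$, then $(w,x(w))\in\cZ$, so $w=0$. Since $f_0^j$ is finite, $(0,a)$ is an isolated zero of the map $(\Phi,\rho)$ from $\C^{k+1}$ to $\C^{k+1}$. Isolated zeros persist under small perturbations. So for large $n$ the map $(\Phi_n,\rho)$ has a zero $(w_n,z_n)\in\Delta\times U'$.

For large $n$, the zero set of $\Phi_n$ in $\Delta\times U'$ is proper over $\Delta$ and has finite fibres. Its components have dimension at least one, so each of them projects onto $\Delta$. On this set $f_w^{j+nq}(z)=z$. By (\ref{eq:iso}), $\det Df_w^{j+nq}(z)$ is constant on a component through $(w_n,z_n)$. The constant is zero, because $f_{w_n}^l(z_n)$ is critical. Taking $w=0$, we find a cycle of $f_0$ which meets $U'$ and contains a critical point. This contradicts (\ref{eq:noncrit}).
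\end{proof}

\begin{proof}[Proof of Theorem C in the repelling case]
Let $\cX$ be the Zariski closure of the union of the local graphs of $x(w)$, where $x$ runs over all cycles contained in $X'$. Then $\ff(\cX)\subset\cX$, and $\cX\subset\cZ$ by Lemma~\ref{lem:mis}. Every component of $\cX$ contains one of these graphs, and so is horizontal. By Lemma~\ref{lem:cycles}, $\cX$ contains $\{0\}\times X$. Hence $\cX$ has a component of dimension at least $k$. As $\cZ$ is irreducible of dimension $k$, we get $\cX=\cZ$ and $\ff(\cZ)=\cZ$.
\end{proof}

\subsection{The superattracting case}
Now assume that $X\subset\Crit f_0$. We first show that $X$ itself persists.

Let $\cO$ be the local ring of $W\times\PP^k$ at the generic point of $\{0\}\times X$. It is regular of dimension two. Its maximal ideal is $\mathfrak m=(w,P)$, where $P$ is an equation of $X$ in an affine chart. Let $\nu$ be the $\mathfrak m$-adic valuation. Since $X$ is fixed and critical, $\ff^*$ is a local endomorphism of $\cO$ with
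\begin{equation}\label{eq:pull}
\ff^*w=w,\qquad\ff^*P\in(w,P^2).
\end{equation}
For each $\phi\in\cO$ the sequence $\nu(\phi\circ\ff^n)$ is non-decreasing. It follows that
$$I=\{\phi\in\cO:\ \nu(\phi\circ\ff^n)\to\infty\}$$
is a prime ideal, with $(\ff^*)^{-1}(I)=I$ and $w\notin I$.

\begin{lemma}\label{lem:I}
The ideal $I$ defines a horizontal hypersurface $\cX$ with $\ff(\cX)=\cX$.
\end{lemma}

\begin{proof}
As $I\ne\mathfrak m$, it is enough to show that $I\ne0$. Let $J\in\cO$ be the Jacobian determinant of $f_w$ in the chart, and suppose that $J\notin I$. Then there are $n\ge1$ and $\mu$ such that $J\circ\ff^{n-1}$ and $J\circ\ff^n$ both have valuation $\mu$. Write $J\circ\ff^{n-1}$ as a form of degree $\mu$ in $w,P$ with coefficients in $\cO$, and apply (\ref{eq:pull}). This gives
$$J\circ\ff^n=a\,w^\mu+\sum_{i=0}^{\mu+1}b_i\,w^iP^{\mu+1-i},\qquad a,b_i\in\cO.$$
Here $a$ is a unit, since the valuation is exactly $\mu$.

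Let $X'$ be a non-empty Zariski open subset of $X$, contained in the chart, such that all these functions are regular and $a\ne0$ at the points of $\{0\}\times X'$. By Lemma~\ref{lem:cycles}, $X'$ contains a cycle. For each point $x$ of this cycle we have $P(x(w))=O(w)$, and so
$$J\circ\ff^n(w,x(w))=a(0,x)\,w^\mu+O(w^{\mu+1}).$$
Thus for small $w\neq0$ the continued cycle contains no critical point. For $w=0$ it does. This contradicts (\ref{eq:iso}).
\end{proof}

It remains to show that $\cC$ eventually lands on $\cX$. This is not a local matter, and we use that $W$ is algebraic. Removing finitely many points other than $0$ from $W$, we may assume that the family has a homogeneous lift $F_w$ with coefficients in $\C[W]$. Let
$$G(w,z)=\lim_{n\to\infty}d^{-n}\log\|F_w^n(z)\|.$$
This function is continuous and plurisubharmonic for $z\ne0$. The current $dd^cG$ descends to a positive closed current $\widehat T$ on $W\times\PP^k$, with continuous local potentials. Let $\pi$ be the projection to $W$. Write $\|w\|$ for the norm in an affine embedding of $W$. By the Nullstellensatz,
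\begin{equation}\label{eq:growth}
\big|G(w,z)-\log\|z\|\big|\le C(1+\log^+\|w\|).
\end{equation}

\begin{lemma}\label{lem:zero}
We have $\widehat T^k\wedge[\cC]=0$.
\end{lemma}

\begin{proof}
Let $\chi(w)$ be the sum of the Lyapunov exponents of the equilibrium measure of $f_w$. Let $\mathcal R_n$ be the set of repelling fixed points of $f_w^n$ in the support of this measure. By \cite{BD}, $\#\mathcal R_n\sim d^{kn}$, and by \cite{BDM},
$$\chi(w)=\lim_{n\to\infty}\frac1{nd^{kn}}\sum_{z\in\mathcal R_n}\log|\det Df_w^n(z)|.$$
The map $f_w^n$ has $1+d^n+\dots+d^{kn}$ fixed points, counted with multiplicity, and at each of them $\log^+|\det Df_w^n|=O(n)$. So the limit does not change if we sum $\log^+|\det Df_w^n|$ over all fixed points. The new sum is determined by $\Lambda_n(f_w)$, and hence $\chi$ is constant. The lemma now follows from the formula $dd^c\chi=\pi_*(\widehat T^k\wedge[\Crit\ff])$ of Bassanelli and Berteloot \cite{BB}.
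\end{proof}

In the language of \cite{GV}, the lemma says that $\cC$ has canonical height zero over $\C(W)$. We conclude by the usual principle that this bounds orders of contact.

\begin{proof}[Proof of Theorem C in the superattracting case]
Suppose that $\ff^n(\cC)\ne\cX$ for all $n$. Choose a polynomial $R(w,z)$, homogeneous of degree $\delta$ in $z$ and with coefficients in $\C[W]$, whose zero set has $\cX$ as its only horizontal component. Then $R(w,F_w^n(z))$ does not vanish identically on $\cC$. Let $\mathcal D_n$ be the effective cycle which it cuts out on $\cC$, and let $\mu_n$ be the multiplicity of $\{0\}\times Y$ in $\mathcal D_n$. In the affine chart $R$ belongs to $I$, and $\ff^m$ maps $\{0\}\times Y$ onto $\{0\}\times X$. So $\mu_n\ge\nu(R\circ\ff^{n-m})\to\infty$.

Consider the function $\varphi(w,[z])=\log|R(w,z)|-\delta G(w,z)$ on $W\times\PP^k$, and the positive closed current $\Theta=\widehat T^{k-1}\wedge[\cC]$. By the Chern--Levine--Nirenberg inequality, $\varphi\circ\ff^n$ is locally integrable with respect to $\Theta$. So
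$$u_n=\pi_*\big((\varphi\circ\ff^n)\,\Theta\big)$$
is a distribution on $W$. The Poincar\'e--Lelong formula and Lemma~\ref{lem:zero} give
$$dd^cu_n=\pi_*\big(\widehat T^{k-1}\wedge[\mathcal D_n]\big)-\delta d^n\,\pi_*\big(\widehat T^k\wedge[\cC]\big)=\pi_*\big(\widehat T^{k-1}\wedge[\mathcal D_n]\big).$$
Hence $u_n$ is subharmonic, and $dd^cu_n$ has an atom at $0$ of mass at least $\mu_n\deg Y$.

On the other hand, (\ref{eq:growth}) gives $\varphi\le C'(1+\log^+\|w\|)$, and so $\varphi\circ\ff^n$ satisfies the same bound. The current $\pi_*\Theta$ is closed of degree zero, so it is a constant. Therefore $u_n\le C''(1+\log^+\|w\|)$, with $C''$ independent of $n$. On an affine curve, such a bound controls the total mass of $dd^cu_n$. Indeed, on the smooth compactification of $W$ the total mass is zero, and the masses at the punctures are bounded below in terms of $C''$. This contradicts $\mu_n\to\infty$.
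\end{proof}

\section{Applications to maps over number fields}\label{sec:appl}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Part (1) follows from the Main Theorem and Northcott's theorem.

By (\ref{eq:Lam}) and Northcott's theorem, $\Lambda$ takes finitely many values on the PCF classes of degree at most $\delta$. Take those irreducible components of the corresponding fibres which contain a PCF class. By (\ref{eq:comp}) they consist of PCF classes, which proves (2).

Let $Z$ be an irreducible subvariety of positive dimension which consists of PCF classes. By (\ref{eq:Lam}), $\Lambda$ takes only algebraic values on $Z(\C)$, so it is constant on $Z$. Thus $Z$ lies in an irreducible component of the fibre over an algebraic point. This component is defined over $\Qbar$ and has positive dimension, so it has points of arbitrarily large height. By (\ref{eq:comp}) it consists of PCF classes, which proves (3).
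\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:units}]
At a place $v$ of good reduction, $f$ extends to an endomorphism of $\PP^k$ over the valuation ring. So $Df^q(x)$ preserves a lattice, and $|\kappa|_v\le1$. The opposite inequality is in Theorem~\ref{thm:mult}.
\end{proof}

\appendix
\section{The radius of convergence of an algebraic function}\label{app:DR}
We prove Lemma~\ref{lem:DR} by the method of generic points of Dwork and Robba \cite{DR}.

{\bf Step 1: removing the ramification at $0$.} Put $e=m!$, $t=s^e$ and $\rho=r^{1/e}$. Let $A'=A_r[s]$, the ring of series which converge on $\{|s|\le\rho\}$. Let $L\subset K((s))$ be the field generated by $A'$ and $\phi(E)$. Its degree over $\Frac A'$ is at most $m$. Let $E'\subset K[[s]]$ be the integral closure of $A'$ in $L$, so that $\phi(E)\subset E'[1/s]$.

The ring $E'$ is unramified over $A'$ away from $s=0$ by hypothesis. It is unramified at $s=0$ by Abhyankar's lemma, since every integer from $1$ to $m$ divides $e$. So $E'$ is free over $A'$ and stable under $\partial=d/ds$. If $\omega$ is a column vector whose entries form a basis, then
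$$\partial^n\omega/n!=G_n\omega$$
for matrices $G_n$ over $A'$. The Taylor coefficients of $\omega$ are $G_n(0)\omega(0)$. It therefore suffices to prove that, in the Gauss norm,
\begin{equation}\label{eq:Gn}
\|G_n\|\le C\,(|e|^2\rho)^{-n}.
\end{equation}
Indeed, the elements of $\phi(E)$ then converge for $0<|t|<|e|^{2e}r$.

{\bf Step 2: the generic point.} Let $\cE$ be the completion of $\Frac A'$ in the Gauss norm. The derivation $\partial$ extends to $\cE$ and to its finite extensions. The map
$$\tau(a)=\sum_{n\ge0}\frac{\partial^na}{n!}\,T^n$$
is a ring homomorphism. Call a finite extension of $\cE$ {\em $\sigma$-good} if $\tau(a)$ converges on $\{|T|<\sigma\}$ for each of its elements $a$. In that case, for $a\ne0$ the series $\tau(a)$ has no zeros in this disc, because $\tau(a)\tau(1/a)=1$. Hence
\begin{equation}\label{eq:good}
|\partial^na/n!|\le|a|\,\sigma^{-n}.
\end{equation}
The field $\cE$ is $\rho$-good, since (\ref{eq:good}) with $\sigma=\rho$ holds on $A'$ and passes to quotients and limits.

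An unramified extension of $\cE$ is also $\rho$-good. Indeed, it is generated by a root $u$ of a monic polynomial with integral coefficients $a_i$ and separable reduction. We have $|\tau(a_i)-a_i|<1$ on each closed disc of radius less than $\rho$. So $\tau(u)$ converges on each such disc, by Hensel's lemma.

If a field is $\sigma$-good and we adjoin to it a root $u$ of $u^p=a$, then the result is $|p|^2\sigma$-good. Indeed, $\tau(u)=u\,(\tau(a)/a)^{1/p}$. By (\ref{eq:good}) we have $|\tau(a)/a-1|\le|T|/\sigma$, and the binomial series for $(1+y)^{1/p}$ converges for $|y|<|p|^{p/(p-1)}$.

{\bf Step 3: conclusion.} Let $\cE'$ be the extension of $\cE$ generated by the conjugates of $L$ over $\Frac A'$. It is Galois, of degree dividing $e$. The value group of $\cE$ is divisible, so the inertia group is a $p$-group. Thus $\cE'$ is obtained from an unramified extension by at most $\operatorname{ord}_p(e)$ cyclic extensions of degree $p$. These are Kummer extensions, since $K$ contains the roots of unity. By Step 2, $\cE'$ is $|e|^2\rho$-good.

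Let $B$ be the invertible matrix over $\cE'$ whose columns are the conjugates of $\omega$. Then $G_n=(\partial^nB/n!)B^{-1}$, and (\ref{eq:Gn}) follows from (\ref{eq:good}).\qed

\section{Cycles in a Zariski open set}\label{app:cycles}
Lemma~\ref{lem:cycles} is contained in the proof of Fakhruddin's theorem on the density of periodic points \cite[Theorem 5.1]{Fa}. Since we need the whole cycle to lie in the open set, we recall the argument. It rests on the following theorem of Hrushovski, see \cite{Va}. Let $V$ be a geometrically irreducible variety over a finite field, and let $Z\subset V\times V$ be a geometrically irreducible subvariety with both projections dominant. Then $Z$ meets the graph of every sufficiently large power of the Frobenius morphism.

Let $X'\subset X$ be open and non-empty. We may assume that $X'$ is smooth. Choose a finitely generated regular ring $R\subset\C$ over which $f$, $X$ and $X'$ have models, such that the model of $X'$ is smooth over $R$ and its fibres are geometrically irreducible and dense in those of $X$. Reduce modulo a maximal ideal of $R$, and denote reduction by a bar.

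By the quoted theorem there is a point $\bar x\in\bar X'$, over a finite field, such that $\bar f(\bar x)$ is the image of $\bar x$ under a power of Frobenius. Since $\bar f$ commutes with Frobenius, $\bar x$ is periodic, say of period $n$, and its cycle lies in $\bar X'$.

The fixed point scheme of $f^n$ in the model of $X$ is finite over $R$. Near $\bar x$ it is defined by $\dim X$ equations in a regular scheme of dimension $\dim X+\dim R$. So it has a component through $\bar x$ which dominates $\operatorname{Spec}R$. This component gives a periodic point in $X(\C)$. Its cycle specialises into $\bar X'$, and therefore lies in $X'$.\qed

\end{document}
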